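\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\be{\mathbf{e}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{The log-normal law for permanents of\\ Gaussian and truncated unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit law of the permanent of an $n\times n$ matrix of independent standard complex Gaussians: $\log|\Per|^2$ is asymptotically normal, with centering $\log n!-\frac16\log n$ and variance $\frac13\log n$. This confirms the log-normal behavior suggested by Aaronson and Arkhipov, although the variance is only one third of that for the determinant. We also find the limit law for the $n\times n$ corner of a Haar unitary matrix of any order $m\ge n$, which is the law of a collision-free amplitude in BosonSampling. In every case the permanent is asymptotically a complex Gaussian times an explicit function of the singular values. We analyze this function by adding the modes of the unitary one at a time, adapting a martingale argument that Perkins and Xu devised for the symmetric Ising perceptron.
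\end{abstract}

\section{Introduction}

The \emph{permanent} of an $n\times n$ matrix is $\Per A=\sum_{\pi\in S_n}\prod_i A_{i\pi(i)}$. Permanents of random matrices arise in combinatorics~\cite{TV09}, in random matrix theory~\cite{Fyo06}, and in quantum computing~\cite{AA13}.

We study two ensembles. For integers $m\ge n$, let $A_{n,m}$ be the top left $n\times n$ corner of a Haar distributed $m\times m$ unitary matrix. Let $A_{n,\infty}$ have independent standard complex Gaussian entries. For fixed $n$, the matrix $\sqrt m\,A_{n,m}$ converges in law to $A_{n,\infty}$ as $m\to\infty$. With $(x)_k=x(x+1)\cdots(x+k-1)$, one has
\[
\E|\Per A_{n,m}|^2=\frac{n!}{(m)_n}\,,\qquad \E|\Per A_{n,\infty}|^2=n!\,.
\]
If $n$ photons enter a random $m$-mode interferometer through distinct modes, then $|\Per A_{n,m}|^2$ is the probability that they leave through $n$ prescribed distinct modes.

\subsection{The distribution of the permanent}

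We ask for the limit law of $\Per A_{n,m}$ as $n\to\infty$. For the Gaussian determinant the answer is classical. The variable $|\det A_{n,\infty}|^2$ is a product of independent Gamma variables~\cite{Goo63}, so its logarithm is asymptotically normal, with centering $\log n!-\frac12\log n$ and variance $\log n$. The factorization comes from interpreting the determinant as a volume, and the permanent has no such interpretation.

The question became prominent through the work of Aaronson and Arkhipov~\cite{AA13} on the hardness of BosonSampling, which needs the permanent to be typically not much smaller than its standard deviation. They showed that $|\Per A_{n,\infty}|^2/n!$ has second moment $n+1$, exactly as for the determinant. They also found that the two distributions look alike for small $n$, and suggested that the permanent is asymptotically log-normal as well.

Later evidence was harder to interpret. Nezami~\cite{Nez21} showed that higher moments of the permanent are exponentially larger than those of the determinant, and argued that moments are unlikely to determine the law. Simulations~\cite{LM22} reach only a few dozen rows. The corresponding question for finite $m$ matters because experiments use $m$ comparable to $n$; see~\cite{BBD23}.

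\subsection{Previous results}

When the entries have nonzero mean, limit theorems for the permanent are known~\cite{RW99}. For centered entries, the known results concern its size. Tao and Vu~\cite{TV09} proved that a random sign matrix has $|\Per|=n^{(1/2+o(1))n}$ with high probability, and Hunter, Kwan and Sauermann~\cite{HKS25} proved that this permanent takes any given value with exponentially small probability.

The closest result to ours is due to Koehler and Leung~\cite{KL26}. They proved the Permanent Anti-Concentration Conjecture of~\cite{AA13}, in the form
\[
\P\big(|\Per A_{n,\infty}|\le\eps\sqrt{n!}\big)\le Cn\eps^2 ,
\]
by comparing the permanent with the determinant in Laplace transform order. This locates $|\Per|^2$ up to a polynomial factor. The comparison is one-sided, and it gives neither the power of $n$ nor the fluctuations.

For finite $m$, moments of the permanent have been computed by representation theory~\cite{Fyo06,Nez21,KKZO26,Mhi26}. Through the Paley--Zygmund inequality these give lower bounds that hold with positive probability. To our knowledge, no limit law was known in either ensemble.

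\subsection{Main results}

Let $\mathcal N$ be a standard real Gaussian and $\zeta$ an independent standard complex Gaussian, so that $\E|\zeta|^2=1$. We write $\Rightarrow$ for convergence in law as $n\to\infty$.

\begin{theorem}\label{thm:gauss}
We have
\[
\frac{\log|\Per A_{n,\infty}|^2-\log n!+\frac16\log n}{\sqrt{\frac13\log n}}\Rightarrow\mathcal N .
\]
\end{theorem}

In particular $|\Per A_{n,\infty}|^2=n!\,n^{-1/6+o(1)}$ with high probability, whereas $|\det A_{n,\infty}|^2=n!\,n^{-1/2+o(1)}$. Theorem~\ref{thm:gauss} is the case $m=\infty$ of the next result. Put
\begin{equation}\label{eq:sigma}
\sigma^2(\alpha)=\log\frac{(1+\alpha)^2}{4\alpha}\,,\qquad \varsigma^2=\min\Big\{\log\frac mn,\ \frac13\log n\Big\}.
\end{equation}

\begin{theorem}\label{thm:haar}
Let $m=m(n)\in[n,\infty]$, let $A=A_{n,m}$, and let $\xi_n=\Per A/\sqrt{\E|\Per A|^2}$.
\begin{enumerate}
\item[(a)] If $m/n\to\alpha\in[1,\infty)$ and $\sigma=\sigma(\alpha)$, then $\xi_n\Rightarrow\zeta\exp(\sigma\mathcal N/2-\sigma^2/4)$.
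\item[(b)] If $m/n\to\infty$, then $(\log|\xi_n|^2+\varsigma^2/2)/\varsigma\Rightarrow\mathcal N$.
\end{enumerate}
\end{theorem}

Thus the normalized permanent of a full Haar unitary matrix is asymptotically Gaussian. The variance of $\log|\xi_n|^2$ in the limit law grows with $m$ until $m\approx n^{4/3}$, where it saturates.

The last result identifies the source of the log-normal factor. Let $h_k(W)$ be the complete homogeneous symmetric polynomial of degree $k$ in the eigenvalues of $W$.

\begin{theorem}\label{thm:PT}
Let $m=m(n)\in[n,\infty]$ and $A=A_{n,m}$. Given the singular values of $A$, the conditional law of
\[
F=\binom{2n-1}{n}\frac{\Per A}{\sqrt{h_n(A^*A)}}
\]
converges weakly, in probability, to the law of $\zeta$.
\end{theorem}

Since $h_n(A^*A)$ can be computed in polynomial time, the singular values predict $|\Per A|^2$ efficiently up to a factor that is bounded in probability.

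\subsection{Overview of the techniques}

We compare the permanent with a \emph{spherical model}, whose partition function is $h_n(A^*A)$. Up to a constant, this is the conditional mean of $|\Per A|^2$ given the singular values. Section~\ref{sec:sph} collects deterministic facts about this model.

In Section~\ref{sec:fluct} we find the fluctuations of $\log h_n$ using an idea of Perkins and Xu~\cite{PX21}. They add the constraints of a perceptron one at a time, so that the normalized number of solutions is a martingale. The overlap of two random solutions governs the size of each increment. The overlap is in turn bounded in terms of the deviation accumulated so far, and a stopping time closes the loop. (Related martingales appear in~\cite{CN95,JKV08}.) For us, each new mode of the unitary matrix plays the role of a constraint.

Our model becomes critical as $m\to\infty$, and this requires a change in the argument. Its direct analogue gives a Gr\"onwall inequality whose coefficient is not summable. We instead run the martingales for many degrees $k$ at once. Concavity of $\log h_k$ bounds the overlap by the \emph{differences} between their logarithms, and these differences are much smaller than the logarithms themselves.

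In Section~\ref{sec:transfer} we return to the permanent. We compute its fourth moment given the singular values, using Howe duality as in~\cite{Nez21}, and then apply Stein's method for eigenfunctions of the Laplacian, following Meckes~\cite{Mec09}.

There is a close analogy with the Sherrington--Kirkpatrick model. Comets~\cite{Com96} compared that model with its spherical version by conditioning on the spectrum. A logarithmic variance at the critical temperature was proved by Landon~\cite{Lan22} for the spherical version and by Du and Huang~\cite{DH26} for the Ising version; their analysis of the critical overlap also uses a comparison of the cube with the sphere. The variance $\frac13\log n$ appears as well in the central limit theorem for the complex Wishart characteristic polynomial at the soft edge~\cite{CL25}. We do not use these results.

\subsection{Extensions and future work}

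Our proofs rely on invariance under the unitary group, and they do not cover real or discrete entries. In the real case we expect the variance to double.

\begin{conjecture}
If $M_n$ has independent uniform $\pm1$ entries, or independent standard real Gaussian entries, then $\big(\log(\Per M_n)^2-\log n!+\frac13\log n\big)\big/\sqrt{\frac23\log n}\Rightarrow\mathcal N$.
\end{conjecture}

When $m$ is comparable to $n$, most outcomes of BosonSampling have several photons in one mode. These correspond to permanents with repeated rows, which we do not treat.

\begin{question}
Does Theorem~\ref{thm:haar}(a) have an analogue for a typical outcome with collisions?
\end{question}

\section{The spherical model}\label{sec:sph}

Throughout, $n$ is large and $C,c>0$ are absolute constants that may change from line to line. Let $W$ be a positive definite $n\times n$ matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Write $s_\mu=s_\mu(W)\ge0$ for the Schur polynomial of the eigenvalues, which is the character of the irreducible representation $V_\mu$ of $GL_n$. Then $h_k=s_{(k)}$, and we set $h_k=0$ for $k<0$. We use the standard identities~\cite{Mac95}
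\begin{gather}
s_{(a,b)}=h_ah_b-h_{a+1}h_{b-1}\,,\qquad s_{(a,b)}(I_x)=\frac{(a-b+1)(x)_a(x-1)_b}{(a+1)!\,b!}\,,\label{eq:schur}\\
\E\,s_\mu(BUB'U^*)=s_\mu(B)s_\mu(B')/s_\mu(I_x)\,.\label{eq:mult}
\end{gather}
In \eqref{eq:mult}, $B$ and $B'$ are fixed $x\times x$ matrices and $U$ is Haar unitary.

The \emph{spherical model with $k$ particles} gives probability $\prod_i\lambda_i^{x_i}/h_k$ to each vector of nonnegative integers $(x_1,\dots,x_n)$ with sum $k$. The name reflects the fact that $h_k$ is proportional to the average of $(v^*Wv)^k$ over the unit sphere. The event $x_i\ge s$ has probability $\lambda_i^sh_{k-s}/h_k$, so the mean of $x_i$ is
\begin{equation}\label{eq:rho}
\rho_i(k)=\sum_{s\ge1}\lambda_i^s\,h_{k-s}/h_k\,.
\end{equation}
Define the free energy, the largest occupation, and the overlap by
\[
f(k)=\log h_k\,,\qquad \nu(k)=\rho_1(k)\,,\qquad R(k,k')=\sum_i\rho_i(k)\rho_i(k')\,.
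\]

\begin{lemma}\label{lem:mono}
The function $f$ is concave. For $k'\le k$ and any $k''$,
\begin{gather*}
\nu(k')\le\nu(k)\le\nu(k')+k-k'\,,\qquad kk'/n\le R(k,k')\le k\nu(k')\,,\\
0\le R(k,k'')-R(k',k'')\le(k-k')\nu(k'')\,.
\end{gather*}
Moreover, if $1\le\ell<k$, $\delta\ge1$ and
\begin{equation}\label{eq:gap}
g:=\frac{f(k)-f(k-\ell)}{\ell}-\frac{f(k+\delta)-f(k)}{\delta}>0\,,
\end{equation}
then $\nu(k)\le\ell+1/g$.
\end{lemma}

\begin{proof}
Concavity is the inequality $s_{(k,k)}\ge0$. It shows that $h_{k-s}/h_k$ is nondecreasing in $k$. By \eqref{eq:rho}, $\rho_i(k)$ is therefore nondecreasing in $k$, and it is nonincreasing in $i$. Since $\sum_i\rho_i(k)=k$, the displayed inequalities follow; the lower bound $kk'/n$ is Chebyshev's sum inequality.

For the last claim, let $r=h_{k-\ell}/h_{k-\ell-1}$. Concavity gives $\log r\ge(f(k)-f(k-\ell))/\ell$. Also $h_{k+\delta}\ge\lambda_1^\delta h_k$, so $\lambda_1/r\le e^{-g}$. By \eqref{eq:rho} and concavity, $\nu(k-\ell)\le\sum_{s\ge1}(\lambda_1/r)^s\le1/g$.
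\end{proof}

The next lemma expresses the overlap through $f$. For $k\ge k'\ge1$, the sum $\sum_{i=0}^{k'}s_{(k+i,k'-i)}$ telescopes to $h_kh_{k'}$. Let $I$ be a random index taking the value $i$ with probability $s_{(k+i,k'-i)}/(h_kh_{k'})$. Write $\langle\cdot\rangle$ for the average over $I$, and set $X=I(I+1+k-k')$.

\begin{lemma}\label{lem:two}
We have $\langle X\rangle=k'+R(k,k')$. When $k=k'$, put $P_j=h_{k+j}h_{k-j}/h_k^2$. Then
\begin{equation}\label{eq:RP}
k+R(k,k)=2\sum_{j\ge1}jP_j\,,\qquad \langle X^2\rangle\le C\langle X\rangle^2 .
\end{equation}
If $P_\ell\le1/e$, then $P_j\le e^{1-j/\ell}$ for all $j$.
\end{lemma}

\begin{proof}
The event $I\ge j$ has probability $h_{k+j}h_{k'-j}/(h_kh_{k'})$. Hence
\[
h_kh_{k'}\langle X\rangle=\sum_{j\ge1}(k-k'+2j)\,h_{k+j}h_{k'-j}\,.
\]
Let $H(x)=\sum_kh_kx^k=\prod_i(1-\lambda_ix)^{-1}$. By \eqref{eq:rho}, $h_kh_{k'}R(k,k')$ is the coefficient of $x^ky^{k'}$ in
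\[
H(x)H(y)\sum_i\frac{\lambda_i^2xy}{(1-\lambda_ix)(1-\lambda_iy)}=\frac1{x-y}\sum_{p,q}(py-qx)\,h_ph_q\,x^py^q .
\]
Expanding $1/(x-y)$ in powers of $y/x$, this coefficient is
\[
\sum_{j\ge1}(k+j)h_{k+j}h_{k'-j}-\sum_{j\ge0}(k'-j)h_{k+j}h_{k'-j}=h_kh_{k'}(\langle X\rangle-k')\,.
\]
This proves the first claim and the identity in \eqref{eq:RP}.

The sequence $P_j$ is log-concave and nonincreasing, with $P_0=1$. This gives the last claim. Finally, let $\ell$ be the first index with $P_\ell\le1/e$. Then $\langle X\rangle\ge\max\{1,\ell(\ell-1)/e\}$, while $\langle X^2\rangle\le C\sum_j j^3P_j\le C\ell^4$.
\end{proof}

\section{Fluctuations of the spherical partition function}\label{sec:fluct}

We generate the spectrum of $A_{n,m}^*A_{n,m}$ by adding one mode at a time. For $t\ge n$, let $v_t\in\C^n$ consist of the first $n$ coordinates of a uniform unit vector in $\C^{t+1}$, independently for different $t$. Set
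\[
W_n=I_n\,,\qquad W_{t+1}=W_t^{1/2}(I_n-v_tv_t^*)W_t^{1/2}.
\]
Write $\E_t$ for expectation given $W_n,\dots,W_t$. A subscript $t$ on $f$, $\nu$ or $R$ refers to the matrix $W_t$.

The matrix $I_n-v_tv_t^*$ is the compression to $\C^n$ of a uniformly random projection of rank $t$ in $\C^{t+1}$, and its law is invariant under unitary conjugation. Two applications of \eqref{eq:mult} give
\begin{equation}\label{eq:step}
\E_t\,s_\mu(W_{t+1})=s_\mu(W_t)\,\frac{s_\mu(I_t)}{s_\mu(I_{t+1})}\,,\qquad
\frac{s_{(a,b)}(I_t)}{s_{(a,b)}(I_{t+1})}=\frac{t(t-1)}{(t+a)(t+b-1)}\,.
\end{equation}
Thus $\E s_\mu(W_m)=s_\mu(I_n)^2/s_\mu(I_m)$. By \eqref{eq:mult}, this is also $\E s_\mu(A_{n,m}^*A_{n,m})$. Schur polynomials span the symmetric polynomials and both spectra lie in $[0,1]$, so the two spectra have the same law.

Define
\begin{equation}\label{eq:fbar}
\bar f_t(k)=\log\E h_k(W_t)=\log\frac{(n)_k^2}{k!\,(t)_k}\,,\qquad Q_t(k)=f_t(k)-\bar f_t(k)\,.
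\end{equation}
The aim of this section is the following theorem. Recall \eqref{eq:sigma}.

\begin{theorem}\label{thm:Q}
Let $m=m(n)\ge n$ be finite. If $m/n\to\alpha<\infty$, then $Q_m(n)\Rightarrow\sigma(\alpha)\mathcal N-\sigma^2(\alpha)/2$. If $m/n\to\infty$, then $(Q_m(n)+\varsigma^2/2)/\varsigma\Rightarrow\mathcal N$.
\end{theorem}

We have $Q_n(k)=0$ and $Q_{t+1}(k)-Q_t(k)=\log(1+Y_{t+1}(k))$, where
\[
Y_{t+1}(k)=\frac{t+k}{t}\cdot\frac{h_k(W_{t+1})}{h_k(W_t)}-1\,.
\]
By \eqref{eq:step}, $\E_tY_{t+1}(k)=0$. Also $-1<Y_{t+1}(k)\le k/t$. The first lemma says that the covariance of these increments is governed by the overlap, through
\[
\Gamma_t(k,k')=\frac{R_t(k,k')-kk'/t}{(t+k)(t+k')}\,.
\]

\begin{lemma}\label{lem:inc}
Let $k,k'\in[n/2,2n]$ and $\eta=\sqrt{n\nu_t(k)}/t$. Then $\E_t|Y_{t+1}(k)|^q\le C\eta^q$ for $2\le q\le6$, and
\[
\E_t[Y_{t+1}(k)Y_{t+1}(k')]\ge\Gamma_t(k,k')\ge0\,,\qquad \E_t[Y_{t+1}(k)^2]\le\Gamma_t(k,k)+C\eta^3 .
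\]
\end{lemma}

We will see that $R_t(n,n)$ is close to $t$ until $t\approx n^{4/3}$ and then stops growing. The total variance is then about $\sum_{n\le t\le n^{4/3}}1/t\approx\frac13\log n$. To prove this we must keep the particles from condensing on the top eigenvalue. Set
\[
K=\log\log n\,,\qquad t_1=n^{4/3}/K\,,\qquad k_0=n+\lfloor n^{2/3}\rfloor\,,\qquad
a_t=\begin{cases}1000\,(t/n)^2,&t\le t_1,\\ K^{10}n^{2/3},&t>t_1.\end{cases}
\]

\begin{defn}
The matrix $W_t$ is \emph{regular} if $\nu_t(k_0)\le a_t$. Let $\tau$ be the first $t\ge n$ at which $W_t$ is not regular.
\end{defn}

Put $\eps_t=\sqrt{na_t}/t$. Direct summation gives
\begin{equation}\label{eq:sums}
\sup_t\eps_t\le K^6n^{-1/2},\qquad \sum_{t\ge n}\eps_t^3\le n^{-1/7},\qquad \sum_{t\ge n}\frac{a_t}{t^2}\le3K^{11}n^{-2/3}.
\end{equation}
Let $\mathcal K$ be the set of integers in $[n/2,k_0]$. Let $\mathcal G$ be the event that $|Y_{t+1}(k)|\le1/2$ for all $t<\tau$ and $k\in\mathcal K$. Define
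\[
M_t(k)=\sum_{s=n}^{t-1}Y_{s+1}(k)\,,\qquad V_t(k)=\sum_{s=n}^{t-1}\Gamma_s(k,k)\,.
\]
The second lemma controls $Q_t$ and its differences up to time $\tau$.

\begin{lemma}\label{lem:diff}
We have $\P(\mathcal G)\to1$. Let $k,k'\in\mathcal K$ and $T\in[n,\infty]$.
\begin{enumerate}
\item[(a)] $\E\big[\mathbf 1_{\mathcal G}\sup_{t\le\tau}|Q_t(k)-M_t(k)+\frac12V_t(k)|\big]\le Cn^{-1/7}$.
\item[(b)] With $b=|k-k'|\sum_{n\le t<T}a_t/t^2$,
\[
\E\Big[\mathbf 1_{\mathcal G}\sup_{t\le T\wedge\tau}|Q_t(k)-Q_t(k')|\Big]\le C\big(b+\sqrt b+n^{-1/14}\big).
\]
\item[(c)] For $1\le\delta\le n/2$ and $y>0$,
\[
\P\Big(\mathcal G,\ \sup_{t\le T\wedge\tau}\big(Q_t(k_0+\delta)-Q_t(k_0)\big)\ge y\Big)\le C\exp\Big(-y+C\sqrt{n\delta}\sum_{n\le t<T}\frac{\eps_t^2}{t}\Big).
\]
\end{enumerate}
\end{lemma}

Part (c) reaches beyond $k_0$ with no regularity assumption there. This is what allows the induction to close.

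\begin{lemma}\label{lem:tau}
We have $\P(\tau<\infty)\to0$.
\end{lemma}

\begin{lemma}\label{lem:R}
The sum $\sum_{n\le t\le t_1}|R_t(n,n)-t|/t^2$ tends to $0$ in probability. With high probability, $R_t(n,n)\le K^{13}n^{4/3}$ for all $t>t_1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Take $k=n$ and omit it from the notation. Lemmas~\ref{lem:diff}(a) and~\ref{lem:tau} give $Q_t=M_t-V_t/2+o_{\P}(1)$, uniformly in $t$. By Lemma~\ref{lem:inc} and \eqref{eq:sums}, the martingale $M_{t\wedge\tau}$ has predictable variation $V_{t\wedge\tau}+o(1)$. The conditional third absolute moments of its increments sum to $o(1)$.

Let $m_1=\min\{m,\lfloor t_1\rfloor\}$. By Lemma~\ref{lem:R},
\[
V_{m_1}=\sum_{t=n}^{m_1-1}\frac{t-n^2/t}{(t+n)^2}+o_{\P}(1)=\sum_{t=n}^{m_1-1}\Big(\frac2{t+n}-\frac1t\Big)+o_{\P}(1)=\sigma^2(m_1/n)+o_{\P}(1)\,.
\]
If $\sigma^2(m_1/n)\to0$, then $M_{m_1}\to0$ in probability. If it is bounded below, the martingale central limit theorem~\cite[Corollary 3.1]{HH80} gives $M_{m_1}/\sigma(m_1/n)\Rightarrow\mathcal N$. Since $\sigma^2(\alpha)=\log\alpha+O(1)$, this proves the theorem along any subsequence with $m\le t_1$.

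If $m>t_1$, Lemma~\ref{lem:R} gives $V_m-V_{m_1}\le CK^{14}$ with high probability. Hence $Q_m-Q_{m_1}=O_{\P}(K^{14})$, which is $o_{\P}(\sqrt{\log n})$. In this case both $\sigma^2(m_1/n)$ and $\varsigma^2$ equal $\frac13\log n+O(\log K)$, and the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:inc}}

Write $Y=Y_{t+1}(k)$ and $Y'=Y_{t+1}(k')$. Since $1/2\le\nu_t(k)\le2n$, we have $1/t\le C\eta$ and $\eta\le C$.

We begin with the moments. Let $\varrho$ be the restriction of $W_t^{\otimes k}/h_k(W_t)$ to the symmetric subspace of $(\C^n)^{\otimes k}$, extended by zero. It is positive with trace one. With $B=I_n-vv^*$ and $v=v_t$,
\[
\Phi(v):=h_k(W_{t+1})/h_k(W_t)=\tr(\varrho B^{\otimes k})\,.
\]
The derivative of $\Phi$ in direction $u$ is $-k\tr[\varrho\,(uv^*+vu^*)\otimes B^{\otimes(k-1)}]$. Because $0\preceq B\preceq I_n$,
\[
0\le k\tr[\varrho\,uu^*\otimes B^{\otimes(k-1)}]\le k\tr[\varrho\,uu^*\otimes I_n^{\otimes(k-1)}]=u^*Nu\,,
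\]
where $N=\mathrm{diag}(\rho_i(k))$ in an eigenbasis of $W_t$. The Cauchy--Schwarz inequality now gives $|\nabla\Phi|^2\le4\nu_t(k)\,v^*Nv$. Also $\|v^*Nv\|_3\le C\tr N/t=Ck/t$. On the unit sphere of $\C^{t+1}$ we have the Poincar\'e inequality $\|\Phi-\E\Phi\|_6\le Ct^{-1/2}\||\nabla\Phi|\|_6$; see~\cite{AS94}. It yields $\|Y\|_6\le C\eta$, with all norms conditional on $W_t$.

For the covariance, assume by symmetry that $k\ge k'$. Expand $h_kh_{k'}$ in Schur polynomials and apply \eqref{eq:step}. Since $(t+k+I)(t+k'-I-1)=(t+k)(t+k'-1)-X$, we obtain
\begin{equation}\label{eq:cov}
1+\E_t[YY']=\Big\langle\frac{1-1/t}{1-Z}\Big\rangle\,,\qquad Z=\frac{t+k+X}{(t+k)(t+k')}\,.
\end{equation}
Lemma~\ref{lem:two} gives $\langle Z\rangle=1/t+\Gamma_t(k,k')$, and Lemma~\ref{lem:mono} gives $\Gamma_t(k,k')\ge0$. The lower bound follows from \eqref{eq:cov} by Jensen's inequality.

If $k=k'$, then $1-Z\ge(t-1)/(t+k)\ge1/4$ and $|Z-1/t|\le(X+k)/t^2$. Expanding \eqref{eq:cov} around $Z=1/t$ and using \eqref{eq:RP},
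\[
\E_tY^2\le\frac{\Gamma_t(k,k)}{1-1/t}+C\,\frac{(k+R_t(k,k))^2}{t^4}\le\Gamma_t(k,k)+C\eta^2/t+C\eta^4 .
\]
The last two terms are at most $C\eta^3$. \qed

\subsection{Proof of Lemma~\ref{lem:diff}}

For $t<\tau$ and $k\in\mathcal K$, Lemma~\ref{lem:inc} applies with $\eta\le\eps_t$. Markov's inequality and \eqref{eq:sums} give $\P(\mathcal G^c)\le Cn\sum_t\eps_t^6=o(1)$.

(a) On $\mathcal G$ we have $\log(1+Y)=Y-Y^2/2+O(|Y|^3)$ at each step before $\tau$. The supremum in (a) is therefore at most
\[
C\sum_{s<\tau}\big(|Y_{s+1}(k)|^3+\eps_s^3\big)+\sup_{t\le\tau}\Big|\sum_{s<t}\big(Y_{s+1}(k)^2-\E_sY_{s+1}(k)^2\big)\Big|\,.
\]
The first term has mean at most $Cn^{-1/7}$. By Doob's inequality, the second has mean at most $C(\sum_s\eps_s^4)^{1/2}\le Cn^{-1/7}$.

(b) For $t<\tau$, Lemma~\ref{lem:mono} shows that $\Gamma_t(k,k)$ and $\Gamma_t(k',k')$ each differ from $\Gamma_t(k,k')$ by at most $C|k-k'|a_t/t^2$. Thus $|V_t(k)-V_t(k')|\le Cb$ for $t\le T\wedge\tau$. By Lemma~\ref{lem:inc},
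\[
\E_t\big(Y_{t+1}(k)-Y_{t+1}(k')\big)^2\le C|k-k'|a_t/t^2+C\eps_t^3\qquad(t<\tau)\,.
\]
Now apply Doob's inequality to $M_t(k)-M_t(k')$ and use part (a).

(c) Let $t<\tau$, $Y=Y_{t+1}(k_0)$ and $Y'=Y_{t+1}(k_0+\delta)$. For every $Y>-1$,
\[
\frac{\mathbf 1\{|Y|\le1/2\}}{1+Y}\le1-Y+Y^2+2|Y|^3 .
\]
Since $0<1+Y'\le3$, Lemma~\ref{lem:inc} gives
\[
\E_t\Big[\frac{1+Y'}{1+Y}\mathbf 1\{|Y|\le1/2\}\Big]\le1+\Gamma_t(k_0,k_0)-\Gamma_t(k_0+\delta,k_0)+\E_t[|Y'|Y^2]+C\eps_t^3 .
\]
The overlap is monotone: $R_t(k_0+\delta,k_0)\ge R_t(k_0,k_0)$. Hence the difference of the two $\Gamma$ terms is at most $\delta(R_t(k_0,k_0)+k_0)/t^3\le C\eps_t^2\delta/t$. Next, $\nu_t(k_0+\delta)\le a_t+\delta$, so H\"older's inequality gives $\E_t[|Y'|Y^2]\le C\eps_t^2(\eps_t+\sqrt{n\delta}/t)$.

The conditional mean above is therefore at most $1+C\eps_t^3+C\eps_t^2\sqrt{n\delta}/t$. Divide each factor by this bound and multiply over the steps before $\tau$. The result is a nonnegative supermartingale, and its maximal inequality gives (c). \qed

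\subsection{Proof of Lemma~\ref{lem:tau}}

By \eqref{eq:fbar}, for $n/2\le k\le2n$ the annealed free energy has curvature
\begin{equation}\label{eq:kappa}
\kappa_t(k):=2\bar f_t(k)-\bar f_t(k+1)-\bar f_t(k-1)=\frac1{t+k}+\frac{n-k}{k(n+k)}+O(n^{-2})\,.
\end{equation}
We apply \eqref{eq:gap} at $k=k_0$. Write $g_t$ for its value at time $t$, and $\bar g_t$ for the same expression with $\bar f_t$ in place of $f_t$. Then
\begin{equation}\label{eq:gg}
g_t=\bar g_t+\frac{Q_t(k_0)-Q_t(k_0-\ell)}{\ell}-\frac{Q_t(k_0+\delta)-Q_t(k_0)}{\delta}\,.
\end{equation}
Summation by parts shows that $\bar g_t=\sum_k\kappa_t(k)\chi(k)$. Here $\chi$ is the tent function supported on $[k_0-\ell,k_0+\delta]$ with $\chi(k_0)=1$. We show that with high probability $W_t$ is regular at every finite time $t\le\tau$, which forces $\tau=\infty$.

\emph{Times $t\le t_1$.} Let $\mathcal T$ be the set of numbers $2^{-i}t_1$, $i\ge0$, that are at least $n$. The blocks $(T/2,T]$ with $T\in\mathcal T$ cover $[n,t_1]$. Put $x_T=T^3/n^4\le K^{-3}$, and note that
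\begin{equation}\label{eq:dyadic}
\sum_{T\in\mathcal T}\big(x_T^{1/4}+n^{-1/14}\big)\to0\,.
\end{equation}
Fix $T\in\mathcal T$, and take $\ell=\lceil(T/n)^2\rceil$ and $\delta=\lfloor n^2/(10T)\rfloor$. For $t\le T$, \eqref{eq:kappa} gives $\kappa_t\ge1/(4T)$ on the support of $\chi$. Thus
\[
\bar g_t\ge\frac{\ell+\delta}{8T}\ge\frac{(n/T)^2}{100}\,.
\]
Consider the two bounds
\begin{equation}\label{eq:two}
|Q_t(k_0)-Q_t(k_0-\ell)|\le\frac1{400}\,,\qquad Q_t(k_0+\delta)-Q_t(k_0)\le\frac{\delta\,(n/T)^2}{400}\qquad(t\le T\wedge\tau)\,.
\end{equation}
For the first we use Lemma~\ref{lem:diff}(b), where $b\le Cx_T$. For the second we use Lemma~\ref{lem:diff}(c), where $y\ge c/x_T$ and
\[
\sqrt{n\delta}\sum_{n\le t<T}\eps_t^2/t\le C\sqrt{n/T}\,\big(1+\log(T/n)\big)\le C\,.
\]
The probability that $\mathcal G$ holds and \eqref{eq:two} fails is thus at most $C(\sqrt{x_T}+n^{-1/14}+e^{-c/x_T})$. By \eqref{eq:dyadic}, with high probability \eqref{eq:two} holds for all $T\in\mathcal T$. On this event, for $t\le\tau$ in the block $(T/2,T]$, equation \eqref{eq:gg} gives $g_t\ge(n/T)^2/200$. Lemma~\ref{lem:mono} then gives $\nu_t(k_0)\le202(T/n)^2\le a_t$.

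\emph{Times $t>t_1$.} Take $\ell=\lceil K^6n^{2/3}\rceil$ and $\delta=\lfloor n^{2/3}\rfloor$. Dropping the first term of \eqref{eq:kappa}, we get
\[
\bar g_t\ge c\,\ell^2/n^2-Cn^{-2/3}\ge cK^{12}n^{-2/3}.
\]
Fix any $k,k'\in\mathcal K$ with $|k-k'|\le2\ell$. Lemma~\ref{lem:diff}(b) with $T=\infty$ applies with $b\le CK^{17}$, so with high probability
\begin{equation}\label{eq:late}
\sup_{t\le\tau}|Q_t(k)-Q_t(k')|\le K^{35/2}.
\end{equation}
Also $\sqrt{n\delta}\sum_t\eps_t^2/t=o(1)$. By Lemma~\ref{lem:diff}(c), with high probability $Q_t(k_0+\delta)-Q_t(k_0)\le K$ for all $t\le\tau$. The last two terms of \eqref{eq:gg} are then at least $-CK^{23/2}n^{-2/3}$ in total, so $g_t\ge n^{-2/3}$. Hence $\nu_t(k_0)\le\ell+n^{2/3}\le a_t$. \qed

\subsection{Proof of Lemma~\ref{lem:R}}

Write $R_t=R_t(n,n)$, and let $P_j$ be as in Lemma~\ref{lem:two} for the matrix $W_t$ and $k=n$.

Fix $T\in\mathcal T$ and $t\le T$. For $j\le n^{2/3}$, \eqref{eq:kappa} gives
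\[
\log P_j=-\frac{j^2}{t+n}+O(j^3/n^2)+\Delta_t(j)\,,\qquad \Delta_t(j)=Q_t(n+j)+Q_t(n-j)-2Q_t(n)\,.
\]
Let $j_0=\lceil2\sqrt T\rceil$. By Lemma~\ref{lem:diff}(b), for $j\le n^{2/3}$,
\begin{equation}\label{eq:Delta}
\E\Big[\mathbf 1_{\mathcal G}\sup_{t\le T\wedge\tau}|\Delta_t(j)|\Big]\le C(1+j/j_0)\big(x_T^{1/4}+n^{-1/14}\big)\,.
\end{equation}
Let $\mathcal H$ be the event that $\mathcal G$ holds, $\tau=\infty$, and $|\Delta_t(j_0)|\le1/2$ for all $T\in\mathcal T$ and $t\le T$. By \eqref{eq:dyadic}, \eqref{eq:Delta} and Lemma~\ref{lem:tau}, $\P(\mathcal H)\to1$.

On $\mathcal H$ we have $P_{j_0}\le1/e$. Hence both $P_j$ and $e^{-j^2/(t+n)}$ are at most $e^{1-j/j_0}$ for all $j$. For $j\le n^{2/3}$ it follows that
\[
\big|P_j-e^{-j^2/(t+n)}\big|\le Ce^{-j/j_0}\big(j^3/n^2+|\Delta_t(j)|\big)\,.
\]
We insert this into \eqref{eq:RP} and use $2\sum_jje^{-j^2/(t+n)}=t+n+O(\sqrt t)$. The terms with $j>n^{2/3}$ contribute at most $CT\exp(-cx_T^{-1/6})$. By \eqref{eq:Delta},
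\[
\E\big[\mathbf 1_{\mathcal H}|R_t-t|\big]\le CT\big(x_T^{1/4}+n^{-1/14}\big)\,.
\]
Dividing by $t^2$ and summing over the blocks $(T/2,T]$, we obtain the first claim from \eqref{eq:dyadic}.

For the second claim, take $\ell=\lceil K^6n^{2/3}\rceil$. Concavity gives $f_t(n+2\ell)-f_t(n)\le2(f_t(n)-f_t(n-\ell))$. By \eqref{eq:kappa} and \eqref{eq:late}, with high probability, for all $t$,
\[
\log P_{2\ell}\le f_t(n)-2f_t(n-\ell)+f_t(n-2\ell)\le-cK^{18}+CK^{35/2}\le-1\,.
\]
Lemma~\ref{lem:two} now gives $R_t\le C\ell^2\le K^{13}n^{4/3}$. \qed

\section{From the spherical model to the permanent}\label{sec:transfer}

Let $\mathcal P$ be the space of homogeneous polynomials of degree $n$ in $z_1,\dots,z_n$. It has dimension $d=\binom{2n-1}{n}$. Give it the inner product, linear in the second argument, for which the monomials $\prod_iz_i^{x_i}/\sqrt{x_i!}$ are orthonormal. A matrix $A$ acts on $\mathcal P$ by the substitution $S(A):z_j\mapsto\sum_iA_{ij}z_i$. With $\be=z_1\cdots z_n$,
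\[
\Per A=\langle\be,S(A)\be\rangle\,,\qquad \tr S(W)=h_n(W)\,.
\]
The space $\mathcal P\otimes\mathcal P$ is the direct sum of the representations $V_{(n+j,n-j)}$ for $0\le j\le n$. Let $\Pi_j$ be the projection on the $j$th summand, and let $d_j$ be its rank. Define
\[
w_j=\|\Pi_j(\be\otimes\be)\|^2\,,\qquad u_j=w_jd^2/d_j\,.
\]
Thus $u_j$ compares the weight that $\be\otimes\be$ gives to the $j$th summand with its share of the dimension.

\begin{defn}
A positive definite matrix $W$ is \emph{flat} if $\lambda_1^n/h_n\le n^{-1/4}$ and, for all $n^{0.7}\le j\le n$, the ratio $P_j=h_{n+j}h_{n-j}/h_n^2$ satisfies $P_j(1+u_j^2)\le n^{-10}$.
\end{defn}

Theorem~\ref{thm:PT} will follow from the next two lemmas.

\begin{lemma}\label{lem:flat}
For any finite $m=m(n)\ge n$, the matrix $W_m$ is flat with high probability.
\end{lemma}

\begin{lemma}\label{lem:stein}
Let $W=W^{(n)}$ be any sequence of deterministic flat matrices. Let $A=UW^{1/2}V$, where $U$ and $V$ are independent Haar unitary matrices. Then $F=d\,\Per A/\sqrt{h_n(W)}$ has $\E|F|^2=1$, and $F\Rightarrow\zeta$.
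\end{lemma}

We first compute the weights. Let $J_{ab}=z_a\partial/\partial z_b$. For $a\ne b$, let $\be_{ab}=J_{ab}\be/\sqrt2$, which is a normalized monomial. Let $w_j'$ be the average of $\|\Pi_j(\be_{ab}\otimes\be_{a'b'})\|^2$ over all $a\ne b$ and $a'\ne b'$. Put $\Lambda(y)=\log\frac{(2+y)^2}{4(1+y)}$.

\begin{lemma}\label{lem:weights}
If $n-j$ is odd, then $w_j=0$. If $n-j$ is even, then $w_j'\le Cw_j$ and
\begin{equation}\label{eq:uglobal}
\log u_j^2\le n\int_0^{j/n}\big(\Lambda(-y)-\Lambda(y)\big)\,dy+C\log n\,.
\end{equation}
Uniformly over $j\le n^{0.7}$ with $n-j$ even, $u_j=2+o(1)$ and $w_j'=(\frac12+o(1))w_j$.
\end{lemma}

\begin{proof}
Identify $\mathcal P\otimes\mathcal P$ with the polynomials of bidegree $(n,n)$ in $z,z'\in\C^n$. Let $O_\theta$ be the substitution $(z,z')\mapsto(\gamma z+\gamma'z',-\gamma'z+\gamma z')$, where $\gamma=\cos(\theta/2)$ and $\gamma'=\sin(\theta/2)$. By $GL_n\times GL_2$ duality~\cite{How95}, the range of $\Pi_j$ consists of the vectors of spin $j$ and weight zero for $SU(2)$. Hence, with $L_j$ the Legendre polynomial and $x=\cos\theta$,
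\[
\langle v,O_\theta v\rangle=\sum_j\|\Pi_jv\|^2L_j(x)\,.
\]
If $v$ is a normalized monomial, the left side is a product over the $n$ coordinates. A coordinate with exponents $(p,p')$ contributes $\sum_r(-1)^r\binom pr\binom{p'}r\gamma^{p+p'-2r}\gamma'^{\,2r}$. This factor equals $1$ at $\theta=0$, vanishes at $\theta=\pi$ if $p\ne p'$, and equals $x$ if $p=p'=1$.

The coefficient of $L_j$ in $x^N$ is
\[
w_j^{(N)}=\frac{(2j+1)\,N!}{(N-j)!!\,(N+j+1)!!}
\]
if $N-j$ is even and nonnegative, and is zero otherwise. Taking $v=\be\otimes\be$ gives $w_j=w_j^{(n)}$.

For $v=\be_{ab}\otimes\be_{a'b'}$, choose four coordinates that include $a,b,a',b'$. They carry total degree $8$, so the product equals $x^{n-4}q(x)$, where $q$ is one of finitely many polynomials of degree at most $4$. We have $q(1)=1$, and $q(-1)=0$ unless $(a,b)=(a',b')$. The even coefficients of $q$ therefore sum to $\frac12+O(n^{-2})$ on average. For $n-j$ even, only these coefficients contribute to $w_j'$. The claims about $w_j'$ now follow from
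\[
\frac{w_j^{(N-2)}}{w_j^{(N)}}=\frac{(N-j)(N+j+1)}{N(N-1)}\,.
\]

Finally, \eqref{eq:schur} gives $d_j=\frac{2j+1}{n+j+1}\binom{2n+j-1}{n-1}\binom{2n-j-2}{n-2}$. From this, $u_j\to2$ for the index $j\in\{0,1\}$ with $n-j$ even, and
\[
\frac{u_{j+2}}{u_j}=\frac{(n+j+2)(2n-j-2)(2n-j-3)}{(n-j-1)(2n+j)(2n+j+1)}\,.
\]
For $j\le n/2$, the logarithm of this ratio is $O((j+1)/n^2+j^3/n^3)$. This gives $u_j=2+o(1)$ for $j\le n^{0.7}$. For general $j$, compare the sum of the logarithms with an integral. Since $\Lambda(-y)-\Lambda(y)=\log\frac{(1+y)(2-y)^2}{(1-y)(2+y)^2}$, we obtain \eqref{eq:uglobal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
The ratio $\lambda_1^n/h_n$ is the probability that $x_1=n$ in the spherical model, so it is at most $\nu_m(n)/n$. By Lemma~\ref{lem:tau}, this is at most $K^{10}n^{-1/3}$ with high probability.

Let $i=\lceil n^{2/3}\rceil$. With high probability,
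\[
Q_m(n)\ge-\log n\,,\qquad \max_{k\le n}Q_m(k)\le2\log n\,,\qquad |Q_m(n)-Q_m(n-i)|\le K^{12}.
\]
The first bound follows from Theorem~\ref{thm:Q}, by passing to subsequences. The second is Markov's inequality. The third follows from Lemmas~\ref{lem:diff}(b) and~\ref{lem:tau}. For $j\ge n^{0.7}$, concavity of $f_m$ gives
\begin{equation}\label{eq:tangent}
\log P_j\le f_m(n-j)-f_m(n)+\frac ji\big(f_m(n)-f_m(n-i)\big)\,.
\end{equation}
Write $f_m(k)=f^\circ(k)-\log(m)_k+Q_m(k)$, where $f^\circ(k)=\log((n)_k^2/k!)$. We bound the contribution of each term to \eqref{eq:tangent}. The term $Q_m$ contributes at most $3\log n+K^{12}j/i$. The term $-\log(m)_k$ is concave in $k$ and $j\ge i$, so it contributes at most $0$. The increments of $f^\circ$ are $\log((n+k)^2/(k+1))$, and summing them gives
\begin{align*}
f^\circ(n)-f^\circ(n-j)&=j\log(4n)+n\int_0^{j/n}\Lambda(-y)\,dy+O(\log n)\,,\\
f^\circ(n)-f^\circ(n-i)&\le i\log(4n)+C\,.
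\end{align*}
Combine these bounds with \eqref{eq:uglobal}. Since $\Lambda(-y)\ge\Lambda(y)\ge y^2/9$ on $[0,1)$,
\[
\log\big(P_j(1+u_j^2)\big)\le-\frac{j^3}{27n^2}+CK^{12}jn^{-2/3}+C\log n\le-\frac{n^{0.1}}{30}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stein}]
Let $\psi=d\,S(A)\be/\sqrt{h_n}$, so that $F=\langle\be,\psi\rangle$. Let $p_j=s_{(n+j,n-j)}(W)/h_n^2$; these numbers sum to one, and $p_j\le P_j$. Apply Schur's lemma to the average over $V$ and then to the average over $U$. This gives
\begin{equation}\label{eq:second}
\E\,\psi\psi^*=I\,,\qquad \E\,(\psi\psi^*)^{\otimes2}=\sum_{j:\ n-j\text{ even}}\frac{u_j^2p_j}{w_j}\,\Pi_j\,.
\end{equation}
In particular $\E|F|^2=1$. The swap of the two tensor factors acts on the range of $\Pi_j$ as $(-1)^{n-j}$. Therefore
\[
\sum_j(-1)^{n-j}p_j=h_n(W^2)/h_n(W)^2\le\lambda_1^n/h_n(W)=o(1)\,,
\]
and this quantity is nonnegative. So the $p_j$ with $n-j$ even sum to $\frac12+o(1)$.

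Let $\Theta$ be the average of $|\langle\be_{ab},\psi\rangle|^2$ over $a\ne b$. By \eqref{eq:second}, Lemma~\ref{lem:weights} and flatness,
\begin{equation}\label{eq:Theta}
\E\Theta=1\,,\qquad \E\Theta^2=\sum_{j:\ n-j\text{ even}}u_j^2p_j\frac{w_j'}{w_j}=1+o(1)\,.
\end{equation}

Now regard $F$ as a function of $U$. Let $E$ range over an orthonormal basis of the anti-Hermitian matrices, and let $\partial_E$ be the derivative along $U\mapsto e^{sE}U$. The Casimir operator $\sum_{a,b}J_{ab}J_{ba}$ acts on $\mathcal P$ as the scalar $\omega=n(2n-1)$, so $\sum_E\partial_E^2F=-\omega F$. Also
\[
\sum_E|\partial_EF|^2=\sum_{a,b}|\langle\be,J_{ab}\psi\rangle|^2=n|F|^2+2n(n-1)\Theta\,.
\]
By \eqref{eq:Theta}, this quantity divided by $\omega$ tends to $1$ in $L^1$. Next,
\[
\sum_E(\partial_EF)^2=-\Big\langle\be\otimes\be,\sum_{a,b}(J_{ab}\otimes J_{ba})\,\psi\otimes\psi\Big\rangle\,.
\]
The Casimir operator acts on $V_{(a,b)}$ as $a(a+n-1)+b(b+n-3)$. It follows that $\sum_{a,b}J_{ab}\otimes J_{ba}$ acts on the range of $\Pi_j$ as $j(j+1)-n$. By \eqref{eq:second}, Lemma~\ref{lem:weights} and flatness,
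\[
\E\Big|\sum_E(\partial_EF)^2\Big|^2=\sum_j\big(j(j+1)-n\big)^2u_j^2p_j=O(n^{2.8})=o(\omega^2)\,.
\]
Thus $G=\mathrm{Re}\,F$ satisfies $\sum_E\partial_E^2G=-\omega G$, and $\omega^{-1}\sum_E(\partial_EG)^2\to\frac12$ in $L^1$. Integration by parts on the unitary group gives
\[
\E[Ge^{isG}]=is\,\E\Big[e^{isG}\,\omega^{-1}\sum_E(\partial_EG)^2\Big]\,.
\]
Hence $\varphi(s)=\E e^{isG}$ satisfies $\varphi'(s)=-s\varphi(s)/2+o(|s|)$, uniformly in $s$, and so $\varphi(s)\to e^{-s^2/4}$. The law of $F$ is invariant under multiplication by a phase. Therefore $F\Rightarrow\zeta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:gauss}, \ref{thm:haar} and~\ref{thm:PT}]
Let $A=A_{n,m}$ and $W=A^*A$. The law of $A$ is invariant under left and right multiplication by unitary matrices. So, given its singular values, $A$ is distributed as in Lemma~\ref{lem:stein}. In particular $\E|\Per A|^2=\E h_n(W)/d^2$, and
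\[
\xi_n=Fe^{Q/2}\,,\qquad Q=\log\frac{h_n(W)}{\E h_n(W)}\,.
\]
For finite $m$, the spectrum of $W$ has the law of the spectrum of $W_m$. Theorem~\ref{thm:Q} then applies to $Q$, and Lemma~\ref{lem:flat} applies to $W$.

Both conclusions extend to $m=\infty$. Indeed, for fixed $n$ and $m\to\infty$, the matrix $mA_{n,m}^*A_{n,m}$ converges in law to its Gaussian counterpart, and so does $Q$, by \eqref{eq:fbar}. Flatness is a closed condition that is invariant under scaling. Theorem~\ref{thm:Q} and Lemma~\ref{lem:flat} hold however fast $m(n)$ grows, so a diagonal argument gives the extension.

Lemma~\ref{lem:stein} now proves Theorem~\ref{thm:PT}. Since $Q$ is a function of the singular values, $F$ is asymptotically independent of $Q$. With Theorem~\ref{thm:Q}, this gives Theorem~\ref{thm:haar}(a). If $m/n\to\infty$, then $\varsigma\to\infty$ while $\log|F|^2=O_{\P}(1)$, which gives Theorem~\ref{thm:haar}(b). Taking $m=\infty$ gives Theorem~\ref{thm:gauss}.
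\end{proof}

\end{document}
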